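\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\dc}{d_{\mathrm{cond}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\bit}{\operatorname{bit}}

\title{Deterministic Approximate Counting of Random Graph Colorings\\ up to Condensation, and Hardness beyond It}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $q\ge3$ and every $d$ below the condensation threshold $\dc(q)$, we give a deterministic fully polynomial-time approximation scheme (\textbf{FPTAS}) for the number of proper $q$-colorings of $G\sim\G(n,d/n)$, with high probability over $G$. The same holds for the antiferromagnetic Potts model. For large $d$, this replaces the condition $q\ge(2+\eta)d$ of Li and Yang by $q\ge(\frac12+\eta)d/\ln d$, which is asymptotically the condition for a coloring to exist.

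For large $q$ we also prove a converse. At every $d>\dc(q)$ where colorings exist with non-vanishing probability, an approximate counting algorithm would find independent sets of size $1.7\frac{\ln d}{d}n$ in $\G(n,d/n)$. Under the standard conjecture that this search problem is hard, the two results determine whether an \textbf{FPTAS} exists at every $d\ne\dc(q)$.
\end{abstract}

\maketitle

\section{Introduction}
The antiferromagnetic Potts model is a multi-spin system in which adjacent vertices prefer different spins. For a graph $G=(V,E)$, an integer $q\ge3$ and an edge interaction $\beta\in[0,1)$, its partition function is
\[
Z_\beta(G)=\sum_{\sigma:V\to[q]}\beta^{|\{uv\in E\,:\,\sigma_u=\sigma_v\}|}.
\]
With $0^0=1$, the value $Z(G)=Z_0(G)$ is the number of proper $q$-colorings of $G$.

The sparse random graph $\G(n,d/n)$ has bounded average degree but unbounded maximum degree. Deterministic algorithms for counting its colorings have relied on correlation decay. Yin and Zhang \cite{YZ16} treated $q>3d+4$, and Li and Yang \cite{LY26a} obtained an \textbf{FPTAS} for $q\ge(2+\eta)d$ and large $d$. Randomized sampling reaches further. Glauber dynamics mixes rapidly asymptotically down to the tree uniqueness threshold $q\approx d$ \cite{LY26b,Sch26}, and Galanis and Zhang \cite{GZ26} sample colorings for $q\ge d/\ln d$. Colorings exist, however, already for $q\ge(\frac12+\eta)d/\ln d$ \cite{AN05}.

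Shortly before colorings disappear, the model undergoes a phase transition called \emph{condensation} \cite{KMRSZ07}. Put
\[
\Phi_\beta(d)=\ln q+\frac d2\ln\Bigl(1-\frac{1-\beta}q\Bigr),
\]
and let $\dc(q,\beta)$ be the supremum of those $d$ for which $\frac1n\ln Z_\beta(\G(n,d/n))$ tends to $\Phi_\beta(d)$ in probability. We write $\Phi=\Phi_0$ and $\dc(q)=\dc(q,0)$. These thresholds were determined in \cite{BCHRV16,CKPZ18}, and
\begin{equation}\label{eq:dcond}
\dc(q)=(2q-1)\ln q-2\ln2+o_q(1).
\end{equation}

The closest algorithmic results concern random \emph{regular} graphs. Chen, Wang and Zhang \cite{CWZ26} proved zero-freeness, and deduced an \textbf{FPTAS}, for colorings and the Potts and hard-core models up to the analogous threshold. Bencs, Huang, Lee, Liu and Regts \cite{BHLLR26} did so independently for the Ising model, following their work on spin glasses \cite{BHLLR25}.

In this work, we reach the condensation threshold on $\G(n,d/n)$. We then show that, for large $q$, counting at any larger density where colorings exist would solve a search problem that is widely believed to be hard.

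\subsection{Main results}

\subsubsection*{Computation model}
Running times count bit operations, and $\bit(\eps)$ is the encoding length of a rational $\eps$. An $\eps$-approximation to $Z\ge0$ is a number in $[(1-\eps)Z,(1+\eps)Z]$. Randomized algorithms occur only in the hardness result, where they may toss coins of bias $d/n$. The parameters $q,\beta,d$ are fixed, and \emph{with high probability} (w.h.p.) means with probability $1-o(1)$ as $n\to\infty$.

\begin{theorem}[Counting below condensation]\label{thm:count}
Fix an integer $q\ge3$, a rational $\beta\in[0,1)$ and a real $0<d<\dc(q,\beta)$. There are a deterministic algorithm $\mathsf A$ and a constant $C$ such that the following holds w.h.p.\ over $G\sim\G(n,d/n)$. For every rational $\eps\in(0,1)$, on input $G$ and $\eps$, the algorithm outputs $\widehat Z$ with $Z_\beta(G)\le\widehat Z\le(1+\eps)Z_\beta(G)$ in
\[
\Bigl(\frac{n+\bit(\eps)}{\eps}\Bigr)^C
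\]
bit operations.
\end{theorem}

For comparison, the Potts corollary of \cite{LY26a} needs $d\,\frac{1-\beta}{1+\beta}<1$ on random graphs, although it allows external fields. For colorings we obtain the following.

\begin{corollary}[Colorings on random graphs]\label{cor:color}
For every $\eta>0$ and all sufficiently large $d$, the number of proper $q$-colorings of $\G(n,d/n)$ admits an \textbf{FPTAS} w.h.p.\ for every $q\ge(\frac12+\eta)d/\ln d$. In fact, for each sufficiently large $d$ it admits one for all $q\ge3$, with at most one exception.
\end{corollary}

The remaining results concern $d>\dc(q)$. Call an infinite set $\mathcal N$ of integers \emph{colorable} if
\[
\inf_{n\in\mathcal N}\Pr[\G(n,d/n)\text{ is $q$-colorable}]>0.
\]
If there is no such set, then $0$ is w.h.p.\ the exact count. Two colorings are \emph{aligned} if a color class of one shares at least $n/(2q)$ vertices with a color class of the other. Let $B_n$ be the probability that $G\sim\G(n,d/n)$ is $q$-colorable and two independent uniform proper colorings of $G$ are aligned.

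\begin{theorem}[Condensation]\label{thm:cond}
There is $q_0$ such that $\liminf_{n\in\mathcal N}B_n>0$ for all $q\ge q_0$, all $d>\dc(q)$ and every colorable set $\mathcal N$.
\end{theorem}

\begin{theorem}[Hardness above condensation]\label{thm:hard}
Let $q\ge q_0$ and $d>\dc(q)$, and let $\mathcal N$ be colorable. There is a constant $\eps_0>0$ with the following property, where $G\sim\G(n,d/n)$ and $n\to\infty$ in $\mathcal N$. If a randomized polynomial-time algorithm outputs an $\eps_0$-approximation to $Z(G)$ w.h.p., then a randomized polynomial-time algorithm finds w.h.p.\ an independent set of $G$ of size at least
\[
0.9\,\frac nq\ \ge\ 1.7\,\frac{\ln d}{d}\,n .
\]
\end{theorem}

The greedy algorithm finds independent sets of density about $\ln d/d$. Whether any efficient algorithm does better is the sparse form of a question of Karp \cite{Kar76}. Local and low-degree algorithms do not \cite{GS17,RV17,Wei22}, and the following is widely believed.

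\begin{conjecture}\label{conj:karp}
For every $\eta>0$ and all sufficiently large $d$, no randomized polynomial-time algorithm finds an independent set of size $(1+\eta)\frac{\ln d}{d}n$ in $\G(n,d/n)$ w.h.p., even along a subsequence of $n$.
\end{conjecture}

Theorems \ref{thm:count} and \ref{thm:hard} immediately give a classification.

\begin{corollary}[Computational threshold]\label{cor:threshold}
Assume Conjecture \ref{conj:karp}. Let $q$ be sufficiently large and $d\ne\dc(q)$. The number of proper $q$-colorings of $\G(n,d/n)$ admits an \textbf{FPTAS} w.h.p.\ if and only if $d<\dc(q)$ or the graph is w.h.p.\ not $q$-colorable.
\end{corollary}

\subsection{Technical overview}

\subsubsection*{Deterministic approximate counting}
After normalization, $Z_\beta(G)$ is the value at a point $\theta$ of a polynomial $P_G$. We show that $|P_G|\le n^{O(1)}$ on a complex neighborhood of $[0,\theta]$. It is known that $P_G(\theta)\ge1/n$ w.h.p., so an additive approximation suffices. We obtain one by analytic continuation of $P_G$ itself, and we never locate its zeros. The change of variables is Barvinok's \cite{Bar16}, and the computation of coefficients follows Patel and Regts \cite{PR17}. Complex second moments were used for random permanents in \cite{EM18}, and truncation without taking a logarithm in \cite{JJL21}.

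Near condensation the second moment of $P_G$ is too large. As in \cite{CWZ26,BHLLR26}, we repair it with an exponentially small bound on atypical overlaps. Here that bound is derived from the value of the free energy alone, by sprinkling edges and using the planting trick of \cite{AC08}.

\subsubsection*{Condensation}
Large independent sets have an overlap gap \cite{CE15,GS17}, so colorings that are not aligned have small overlap. A cavity estimate, in the spirit of Talagrand's high-temperature arguments \cite{Tal11}, improves a small overlap to a vanishing one. If $B_n\to0$, a random coloring therefore looks locally like a planted one. The size of the planted cluster is a local quantity, an insight of \cite{BCHRV16} that we prove in the form we need. Above $\dc(q)$ such a cluster would contain more colorings than the graph has.

\subsubsection*{From counting to search}
Adding a small star at random vertices barely changes the law of the graph. A counting algorithm can thus estimate the probability that a few given vertices have the same color. By Theorem \ref{thm:cond}, one large independent set is close to a color class in a constant fraction of all colorings, and these probabilities reveal it.

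\subsection{Discussion}

\subsubsection*{What remains open}
The point $d=\dc(q)$ is not covered, and the hardness result needs large $q$. Colorable sets with $d>\dc(q)$ can exist only for $d\le(2q-1)\ln q-1+o_q(1)$ \cite{Coj13}. They are predicted to exist throughout this window, but we know no proof that the window contains any. If it contains none, then an \textbf{FPTAS} exists unconditionally at every $d\ne\dc(q)$.

\subsubsection*{Comparison with correlation decay}
Our algorithm produces no coloring and no certificate that its answer is correct. It uses the randomness of the graph and the absence of external fields. In particular, it does not supersede the results of \cite{LY26a} on general graphs of bounded connective constant.

\subsection{Organization}
Section \ref{sec:pre} collects notation and the results we quote. Sections \ref{sec:complex} and \ref{sec:alg} prove Theorem \ref{thm:count}. Section \ref{sec:cond} proves Theorem \ref{thm:cond}, and Section \ref{sec:hard} proves Theorem \ref{thm:hard}.

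\subsection{AI disclosure}
This paper, including its proofs, was written by an AI system.

\section{Preliminaries}\label{sec:pre}

\subsection{Mathematical notations}
The vertex set is $[n]$. The norm $\|\cdot\|$ is Euclidean, for vectors and for matrices. We write $\E_\sigma$ and $\E_{\sigma,\tau}$ for averages over independent uniform assignments in $[q]^n$.

\subsection{Overlaps}
For assignments $\sigma,\tau$, define
\[
a_i(\sigma)=\frac1n\sum_v\Bigl(\ind{\sigma_v=i}-\frac1q\Bigr),\qquad
\Gamma_{ij}(\sigma,\tau)=\frac1n\sum_v\Bigl(\ind{\sigma_v=i}-\frac1q\Bigr)\Bigl(\ind{\tau_v=j}-\frac1q\Bigr).
\]
The entries of $a$, and all rows and columns of $\Gamma$, sum to zero. For a tuple $s$ of $k\in\{1,2\}$ assignments, let $\rho(s)$ be its empirical distribution on $[q]^k$, and put $\chi(s)^2=q^k\|\rho(s)-q^{-k}\mathbf 1\|^2$. Then
\begin{equation}\label{eq:chi}
\chi(\sigma)^2=q\|a(\sigma)\|^2\le q-1,\qquad
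\chi(\sigma,\tau)^2=\chi(\sigma)^2+\chi(\tau)^2+r(\sigma,\tau),
\end{equation}
where $r(\sigma,\tau)=q^2\|\Gamma(\sigma,\tau)\|^2$.

There are at most $(n+1)^{q^k}$ empirical distributions. A uniform tuple has a given one with probability at most $e^{-nI}$, where $I$ is its relative entropy with respect to the uniform distribution. We use Pinsker's bound $I\ge\chi^2/(2q^k)$ and the expansion $I=(\frac12+O(\chi))\chi^2$.

Put $f_\sigma(u,v)=1-q\ind{\sigma_u=\sigma_v}$. Since $f_\sigma(u,v)=-q\sum_i(\ind{\sigma_u=i}-\frac1q)(\ind{\sigma_v=i}-\frac1q)$, a uniform $e\in[n]^2$ satisfies
\begin{equation}\label{eq:f}
\E f_\sigma(e)=-\chi(\sigma)^2,\qquad \E f_\sigma(e)f_\tau(e)=r(\sigma,\tau).
\end{equation}

\subsection{The condensation threshold}

\begin{theorem}[\cite{CKPZ18,CEJKK18,CKM20}]\label{thm:RS}
Let $q\ge3$, $\beta\in[0,1)$ and $G\sim\G(n,d/n)$.
\begin{enumerate}
\item $\dc(q,\beta)\le\bigl(\frac{q-1+\beta}{1-\beta}\bigr)^2$.
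\item If $d<\dc(q,\beta)$, then $Z_\beta(G)\big/\bigl(q^n(1-\frac{1-\beta}q)^{|E(G)|}\bigr)$ converges in distribution to an almost surely positive random variable.
\item If $d>\dc(q)$, there is $g>0$ such that $Z(G)\le e^{n(\Phi(d)-g)}$ w.h.p.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are in \cite{CEJKK18} for $\beta>0$, and in \cite[Theorems 2.6 and 1.3]{CKM20} for $\beta=0$. Part (3) is \cite[Theorem 1.2]{CKPZ18}.

In the \emph{planted model}, $\sigma^*\in[q]^n$ is uniform, and $G^*$ joins each pair of differently colored vertices independently with probability $d^*/n$, where $d^*=dq/(q-1)$. The \emph{cluster} $\mathcal C$ is the set of proper colorings $\tau$ of $G^*$ with $|\{v:\tau_v=\sigma^*_v=i\}|\ge0.51n/q$ for every $i$.

\begin{theorem}[{\cite[Section 3.1]{BCHRV16}, building on \cite{CV13}}]\label{thm:cluster}
Let $q$ be sufficiently large and $(2q-1)\ln q-2\le d\le(2q-1)\ln q$. If there is $g>0$ such that $|\mathcal C|\le e^{n(\Phi(d)-g)}$ w.h.p., then $d\le\dc(q)$.
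\end{theorem}

\subsection{Product spaces}
A function $Y$ of $M$ independent coordinates is \emph{$\ell$-Lipschitz} if changing one coordinate changes $Y$ by at most $\ell$. McDiarmid's inequality then bounds each tail at distance $t$ from $\E Y$ by $\exp(-2t^2/(M\ell^2))$. We also need reverse hypercontractivity.

\begin{theorem}[\cite{MOS13}]\label{thm:MOS}
On a finite product probability space, let $T$ be the Markov operator that resamples each coordinate independently with probability $\delta$. If $h\ge0$, $p'<p<1$ and $1-\delta\le\frac{1-p}{1-p'}$, then $\|Th\|_{p'}\ge\|h\|_p$.
\end{theorem}

\subsection{Erd\H os--R\'enyi random graphs}
Condition $\G(n,d/n)$ on having $m=(d/2+o(1))n$ edges. A fixed $\sigma$ is then proper with probability at most $(1-\frac1q-\|a(\sigma)\|^2+O(\frac1n))^m$. Hence
\begin{equation}\label{eq:first}
\E\,|\{\text{proper }\sigma:\|a(\sigma)\|^2\ge t\}|\le e^{n(\Phi(d)-dt/2+o(1))}.
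\end{equation}
We have $\frac1{q-1/2}<-\ln(1-\frac1q)<\frac1{q-1}$. So $\Phi(d)\le\frac1{q-1}$ for $d\ge(2q-1)\ln q-2$. Also $\Phi(d)<0$ for $d\ge(2q-1)\ln q$, and then the graph is w.h.p.\ not $q$-colorable.

\begin{lemma}\label{lem:subgraphs}
There is $A=A(d)$ such that w.h.p., for all $k\ge1$, $\G(n,d/n)$ has at most $n^2A^k$ connected subgraphs with $k$ edges.
\end{lemma}
\begin{proof}
Such a subgraph has $v\le\min\{n,k+1\}$ vertices. The expected number with $v$ vertices is at most
\[
\Bigl(\frac{en}v\Bigr)^v\Bigl(\frac{ev^2}{2k}\Bigr)^k\Bigl(\frac dn\Bigr)^k
=e^v\Bigl(\frac nv\Bigr)^{v-k}\Bigl(\frac{evd}{2k}\Bigr)^k\le en(e^2d)^k .
\]
Take $A=4e^2d$, and apply Markov's inequality and a union bound over $k$.
\end{proof}

\begin{lemma}\label{lem:perturb}
Each of the following graphs is within total variation distance $o(1)$ of $\G(n,d/n)$:
\begin{enumerate}
\item the union of $\G(n,d/n)$ and a fixed forest placed on uniformly random distinct vertices;
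\item $\G(n-k,d/n)$ together with $k$ isolated vertices, uniformly relabeled, for fixed $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The density with respect to $\G(n,d/n)$ is $X/\E X$, where $X$ counts labeled copies of the forest in (1), and $k$-tuples of isolated vertices in (2). Pairs of locations that share a vertex contribute $O((\E X)^2/n)$ to $\E X^2$, and disjoint locations are asymptotically independent. Thus $\operatorname{Var}X=o((\E X)^2)$, so $\E|X/\E X-1|\to0$.
\end{proof}

\section{A Polynomial Bound in the Complex Plane}\label{sec:complex}
In this section, $q,\beta,d$ are as in Theorem \ref{thm:count}. Set $\theta=\frac{1-\beta}{q-1+\beta}\le\frac1{q-1}$. Theorem \ref{thm:RS}(1) gives $d\theta^2<1$. For a multigraph $G$, define
\[
w_z(\sigma)=\prod_{e\in E(G)}\bigl(1+zf_\sigma(e)\bigr),\qquad P_G(z)=\E_\sigma w_z(\sigma).
\]
The weights $w_x(\sigma)$ are nonnegative for $x\in[0,\theta]$, and
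\begin{equation}\label{eq:ZP}
Z_\beta(G)=q^n(1+\theta)^{-|E(G)|}P_G(\theta).
\end{equation}

\begin{proposition}\label{prop:bound}
There is an open set $U\subseteq\mathbb C$ containing $[0,\theta]$ such that $\sup_U|P_G|\le n^{q^2}$ w.h.p.\ over $G\sim\G(n,d/n)$.
\end{proposition}

Let $H_M$ be the multigraph with $M$ independent uniform edges from $[n]^2$. For $M=O(n)$ it is simple with probability $\Omega(1)$, and conditioned on being simple it is the uniform graph $\G(n,M)$. It therefore suffices to prove the proposition for $H_m$, where $m=(d/2+o(1))n$ is an arbitrary sequence and $U$ does not depend on the sequence.

Fix $\eta>0$ with $d+2\eta<\dc(q,\beta)$, and put $m'=\lfloor\eta n\rfloor$. The constants $c_1,c_2,\dots$ are positive and depend only on $q,\beta,d$. Terms $o(n)$ may also depend on the real parameter $x$, which is always fixed as $n\to\infty$. Unless stated otherwise, the multigraph is $H_m$ and $P=P_{H_m}$.

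\subsection{First estimates}

\begin{lemma}\label{lem:lower}
For $x\in[0,\theta]$ and $M\in\{m,m+m'\}$, we have $P_{H_M}(x)\ge e^{-o(n)}$ with probability $\Omega(1)$.
\end{lemma}
\begin{proof}
Suppose that $2M_0/n\to d_0<d_1<\dc(q,\beta)$. Couple the graphs so that $\G(n,M_0)\subseteq\G(n,d_1/n)$ w.h.p. Adding edges cannot increase $Z_\beta$. So \eqref{eq:ZP} and Theorem \ref{thm:RS}(2) give
\[
P_{\G(n,M_0)}(\theta)\ge(1+\theta)^{-(d_1-d_0)n/2-o(n)}\quad\text{w.h.p.}
\]
Letting $d_1\downarrow d_0$ shows that $P_{\G(n,M_0)}(\theta)\ge e^{-o(n)}$ w.h.p.

Now let $G\sim\G(n,M)$, and let $G_1$ keep each edge of $G$ independently with probability $p=x/\theta$. Since $1+xf=(1-p)+p(1+\theta f)$, we have $P_G(x)=\E[P_{G_1}(\theta)\mid G]$. The first paragraph applies to $G_1$ given its number of edges. As $P_{G_1}(\theta)\ge0$, it follows that $P_G(x)\ge e^{-o(n)}$ w.h.p. Finally, $H_M$ is simple with probability $\Omega(1)$.
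\end{proof}

\begin{lemma}\label{lem:annealed}
There are $\delta,\gamma,\kappa_0\in(0,\frac12)$ such that the following hold for large $n$ and all $\zeta\ge0$.
\begin{enumerate}
\item For $x\in[0,\theta]$ and any $H_M$, we have $\E w_x(\sigma)\le1$ and
\[
\E_\sigma\bigl[\ind{\chi(\sigma)\ge\zeta}\,\E w_x(\sigma)\bigr]\le(n+1)^qe^{-\gamma\zeta^2n}.
\]
\item For $z$ within distance $\kappa_0$ of $[0,\theta]$,
\[
\E_{\sigma,\tau}\bigl[\ind{\zeta\le\chi(\sigma,\tau)\le\delta}\,|\E w_z(\sigma)w_{\bar z}(\tau)|\bigr]\le(n+1)^{q^2}e^{-\gamma\zeta^2n}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:f}, $\E w_x(\sigma)=(1-x\chi(\sigma)^2)^M\in[0,1]$. Pinsker's bound gives (1).

For (2), $\E w_z(\sigma)w_{\bar z}(\tau)=(1+t)^m$ with $t=-z\chi(\sigma)^2-\bar z\chi(\tau)^2+|z|^2r(\sigma,\tau)$. Write $\chi=\chi(\sigma,\tau)$. If $\kappa_0\le\theta^2$, then \eqref{eq:chi} gives $\operatorname{Re}t\le(\theta+\kappa_0)^2\chi^2$ and $|t|\le\chi^2$. Also $|1+t|\le\exp(\operatorname{Re}t+|t|^2/2)$. An empirical distribution with $\chi\le\delta$ thus contributes at most
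\[
\exp\Bigl(\frac{n\chi^2}2\bigl(d(\theta+\kappa_0)^2-1+O(\delta)+o(1)\bigr)\Bigr).
\]
Since $d\theta^2<1$, this is at most $e^{-\gamma\chi^2n}$ for small $\kappa_0,\delta,\gamma$.
\end{proof}

We split $|P(z)|^2=N(z)+F(z)$ into near and far pairs:
\[
N(z)=\E_{\sigma,\tau}\bigl[\ind{\chi(\sigma,\tau)\le\delta}w_z(\sigma)w_{\bar z}(\tau)\bigr],\qquad
F(z)=\E_{\sigma,\tau}\bigl[\ind{\chi(\sigma,\tau)>\delta}w_z(\sigma)w_{\bar z}(\tau)\bigr].
\]
Exchanging $\sigma$ and $\tau$ shows that both are real.

\subsection{Exponential bounds on far pairs}
Fix $x\in(0,\theta]$ with $(q-1)x<1$, and set
\[
L=L(x)=1+\ln\frac{1+x}{1-(q-1)x},\qquad \omega=\frac{x^2}L\le1 .
\]
Replacing one edge changes each $\ln w_x(\sigma)$ by at most $L$. We track the dependence on $L$ because it diverges at the hard constraint.

For a tuple $s$ of one or two assignments, let $\Pr^s$ and $\E^s$ refer to independent edges whose law is proportional to $\prod_{\sigma\in s}(1+xf_\sigma(e))$. This is the law of $H_M$ tilted by $\prod_{\sigma\in s}w_x(\sigma)$.

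\begin{lemma}\label{lem:transfer}
Let $(k,M,W)$ be $(1,m+m',P_{H_{m+m'}}(x))$ or $(2,m,N(x))$. Let $Y$ be an $\ell$-Lipschitz function of the $M$ edges that is invariant under relabeling vertices, with $\ell=O(1)$. If $\E[W\ind{Y\le y}]\ge e^{-o(n)}$, then every $k$-tuple $s$ with $\chi(s)\le\delta$ satisfies
\[
\E^sY\le y+8\ell M\chi(s)+o(n).
\]
\end{lemma}
\begin{proof}
Let $\zeta_n\to0$ slowly. By Lemma \ref{lem:annealed}, tuples with $\chi>\zeta_n$ contribute less than half of $\E[W\ind{Y\le y}]$, and $\E W\le(n+1)^{q^2}$. So some $s'$ with $\chi(s')\le\zeta_n$ has $\Pr^{s'}[Y\le y]\ge e^{-o(n)}$. McDiarmid's inequality gives $\E^{s'}Y\le y+o(n)$.

After relabeling, $s$ and $s'$ differ on a fraction $t\le\frac12\|\rho(s)-\rho(s')\|_1\le\frac12(\chi(s)+\zeta_n)$ of the vertices. Their unnormalized edge densities lie in $[0,4]$, have mean at least $\frac12$ by \eqref{eq:f}, and differ on at most a fraction $2t$ of $[n]^2$. The two edge laws are therefore within total variation distance $16t$. Coupling the edges one at a time gives $|\E^sY-\E^{s'}Y|\le16t\ell M$.
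\end{proof}

\begin{lemma}\label{lem:far}
W.h.p.\ $F(x)\le e^{-c_1\omega^2n}$.
\end{lemma}
\begin{proof}
Add independent uniform edges $e_1,\dots,e_{m'}$ to $H_m$. Put $t=x\delta^2/q^2$ and $g_\tau=f_\tau+\chi(\tau)^2$, and define
\[
Y=\ln\E_\tau\Bigl[w_x(\tau)\exp\Bigl(t\sum_{j\le m'}g_\tau(e_j)\Bigr)\Bigr],
\]
where $w_x$ uses only the first $m$ edges. This function is $L$-Lipschitz. The variable $g_\tau(e_j)$ has mean zero and takes two values at distance $q$. By Hoeffding's lemma, $\E e^Y\le e^{m't^2q^2/8}$, so $Y\le m't^2q^2/8+\sqrt n$ w.h.p. Lemmas \ref{lem:lower} and \ref{lem:transfer} now show that, for $\zeta\le\delta/\sqrt{12q}$ and every $\sigma$ with $\chi(\sigma)\le\zeta$,
\begin{equation}\label{eq:Yupper}
\E^\sigma Y\le m't^2q^2/8+8L(m+m')\zeta+o(n).
\end{equation}

For such $\sigma$, let $\Psi_\sigma=\E_\tau[\ind{r(\sigma,\tau)\ge\delta^2/3}\,w_x(\tau)]$. For each $\tau$ counted here, \eqref{eq:f} gives
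\[
\E^\sigma g_\tau(e_j)=\frac{x\bigl(r(\sigma,\tau)-\chi(\sigma)^2\chi(\tau)^2\bigr)}{1-x\chi(\sigma)^2}\ge\frac{x\delta^2}4 .
\]
Restrict the average in $Y$ to these $\tau$, and apply Jensen's inequality to the probability measure proportional to $w_x(\tau)$ on them. Under $\Pr^\sigma$ the added edges are independent of this measure, so
\[
\E^\sigma Y\ge\E^\sigma\ln\Psi_\sigma+m'tx\delta^2/4 .
\]
Comparing with \eqref{eq:Yupper} yields
\[
\E^\sigma\ln\Psi_\sigma\le-\frac{m'x^2\delta^4}{8q^2}+8L(m+m')\zeta+o(n).
\]
With $\zeta=c_2\omega$ for a small $c_2$, this is at most $-2c_3x^2n$. McDiarmid's inequality gives $\Pr^\sigma[\Psi_\sigma>e^{-c_3x^2n}]\le e^{-c_4\omega^2n}$.

Call $\sigma$ \emph{bad} if $\chi(\sigma)>\zeta$ or $\Psi_\sigma>e^{-c_3x^2n}$, and let $P_{\rm bad}=\E_\sigma[\ind{\sigma\text{ bad}}w_x(\sigma)]$. The last estimate and Lemma \ref{lem:annealed}(1) give $\E P_{\rm bad}\le e^{-c_5\omega^2n}$. By \eqref{eq:chi}, a far pair in which neither member is bad has $r\ge\delta^2/3$. Hence
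\[
F(x)\le P(x)\bigl(e^{-c_3x^2n}+2P_{\rm bad}\bigr).
\]
Since $\E P(x)\le1$, Markov's inequality for $P(x)$ and for $P_{\rm bad}$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:min}
For large $n$, $\E\min\{N(x),F(x)\}\le e^{-c_6\omega^4n/L^2}$.
\end{lemma}
\begin{proof}
Let $Y=\ln F(x)$, which is $2L$-Lipschitz, and let $y=-c_1\omega^2n$. By Lemmas \ref{lem:lower} and \ref{lem:far}, with probability $\Omega(1)$ both $Y\le y$ and $N(x)=P(x)^2-F(x)\ge e^{-o(n)}$. So Lemma \ref{lem:transfer} applies with $k=2$.

Take $\zeta=c_7\omega^2/L$ for a small $c_7$. Every pair $s$ with $\chi(s)\le\zeta$ has $\E^sY\le y/2$, and hence $\Pr^s[Y>y/4]\le e^{-c_8\omega^4n/L^2}$. By Lemma \ref{lem:annealed}(2),
\[
\E\min\{N(x),F(x)\}\le e^{y/4}+\E[N(x)\ind{Y>y/4}]
\le e^{y/4}+(n+1)^{q^2}\bigl(e^{-\gamma\zeta^2n}+e^{-c_8\omega^4n/L^2}\bigr).\qedhere
\]
\end{proof}

\subsection{Complex parameters}

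\begin{proof}[Proof of Proposition \ref{prop:bound}]
For $x$ as above, put $\lambda(x)=c_9x^8/L(x)^6$. Lemmas \ref{lem:far} and \ref{lem:min} give
\begin{equation}\label{eq:rate}
F(x)\le e^{-\lambda(x)n}\ \text{ w.h.p.},\qquad \E\min\{N(x),F(x)\}\le e^{-\lambda(x)n}.
\end{equation}
Since $F(0)$ is the probability that a uniform pair is far, \eqref{eq:rate} also holds at $x=0$ with some $\lambda(0)>0$.

Fix $x_0\in[0,\theta]$. We claim that there are $0<\kappa\le\kappa_0$ and a point $x$ satisfying \eqref{eq:rate} such that
\begin{equation}\label{eq:dominate}
|1+zf|\le e^{\lambda(x)/(3d)}(1+xf)\qquad\text{for }|z-x_0|\le\kappa,\ f\in\{1,1-q\}.
\end{equation}
If $(q-1)x_0<1$, take $x=x_0$ and $\kappa$ small. If $(q-1)x_0=1$, take $x=x_0-\kappa$. Then $|1-(q-1)z|\le1-(q-1)x$ and $|1+z|\le e^{2\kappa}(1+x)$. Moreover $\lambda(x)=\Omega(\ln^{-6}(1/\kappa))$ as $\kappa\to0$, so \eqref{eq:dominate} again holds for small $\kappa$.

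Let $\Lambda=e^{\lambda(x)n/2}$. For large $n$ and $|z-x_0|\le\kappa$, \eqref{eq:dominate} gives $|N(z)|\le\Lambda N(x)$ and $|F(z)|\le\Lambda F(x)$. Since $N(z)=|P(z)|^2-F(z)\ge-|F(z)|$, the negative part of $N(z)$ satisfies
\[
N(z)^-\le\Lambda\min\{N(x),F(x)\}.
\]
By \eqref{eq:rate} and Lemma \ref{lem:annealed}(2),
\[
\E N(z)^+=\E N(z)+\E N(z)^-\le(n+1)^{q^2}+1 .
\]
W.h.p.\ $\Lambda F(x)\le1$, and then $|P(z)|^2\le N(z)^++1$ throughout the disk. By Markov's inequality, the integral of $|P|^2$ over the disk is at most $n^{q^2+1}$ w.h.p. The mean value inequality then gives $|P(z)|\le n^{q^2}$ for $|z-x_0|<\kappa/2$. Finitely many of these smaller disks cover $[0,\theta]$, and we let $U$ be their union.
\end{proof}

\section{Approximate Counting below the Condensation Threshold}\label{sec:alg}
In this section, we turn Proposition \ref{prop:bound} into an algorithm.

\subsection{Computing low-order coefficients}

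\begin{lemma}\label{lem:coeff}
On the event of Lemma \ref{lem:subgraphs}, for every $K$, the coefficients of $P_G$ of degree at most $K$ can be computed exactly in $n^{O(1)}e^{O(K)}$ bit operations.
\end{lemma}
\begin{proof}
For $J\subseteq E$, let $P_J$ be the polynomial of the graph with edge set $J$; note that $P_J(0)=1$. Let $\ell_k(J)$ be the coefficient of $z^k$ in the formal series $\ln P_J$. By M\"obius inversion,
\[
\ell_k(E)=\sum_{J\subseteq E}b_k(J),\qquad b_k(J)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\ell_k(J').
\]
The function $\ell_k$ is additive over vertex-disjoint unions, so $b_k(J)=0$ for disconnected $J$. It is also a polynomial of degree at most $k$ in the edge indicators, so $b_k(J)=0$ for $|J|>k$.

List the connected sets $J$ with at most $K$ edges by adding one edge at a time and discarding repetitions. There are $n^2e^{O(K)}$ of them. Each has at most $2^K$ subsets $J'$, and each $P_{J'}$ is computed from at most $q^{K+1}$ assignments. This gives $\ell_1(E),\dots,\ell_K(E)$. Exponentiating the series gives the required coefficients. All numbers involved have $(K\ln n)^{O(1)}$ bits.
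\end{proof}

\subsection{Approximation scheme to the partition function}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Assume the events of Proposition \ref{prop:bound} and Lemma \ref{lem:subgraphs}, and that $P_G(\theta)\ge1/n$. The last event holds w.h.p.\ by Theorem \ref{thm:RS}(2). None of these events depends on $\eps$.

By \cite[Lemma 2.2.3]{Bar16}, for every neighborhood of $[0,1]$ there is a real polynomial that fixes $0$ and $1$ and maps a closed disk about $0$ of radius greater than one into that neighborhood. Rescale it and slightly perturb its coefficients. We obtain a rational $R>1$ and a rational polynomial $\varphi$ with $\varphi(0)=0$, $\varphi(1)=\theta$ and $\varphi(\{|w|\le R\})\subseteq U$. Both depend only on $q,\beta,d$.

Write $P_G(\varphi(w))=\sum_kp_kw^k$. Cauchy's estimate gives $|p_k|\le n^{q^2}R^{-k}$. Let $K=O(\ln(n/\eps))$ be the least nonnegative integer with $n^{q^2}R^{-K}/(R-1)\le\eps/(2n)$. Then
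\[
\widehat P=\frac\eps{2n}+\sum_{k\le K}p_k
\qquad\text{satisfies}\qquad
P_G(\theta)\le\widehat P\le P_G(\theta)+\frac\eps n\le(1+\eps)P_G(\theta).
\]
Since $\varphi(0)=0$, the numbers $p_0,\dots,p_K$ depend only on the coefficients of $P_G$ of degree at most $K$. Lemma \ref{lem:coeff} computes these within the stated time. The algorithm outputs $q^n(1+\theta)^{-|E|}\widehat P$, which is correct by \eqref{eq:ZP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:color}]
If $q\ge(\frac12+\eta)d/\ln d$ and $d$ is large, then $d<\dc(q)$ by \eqref{eq:dcond}. If $d\ge(2q-1)\ln q$, the algorithm outputs $0$. For large $d$, the only values of $q$ not covered by this case or by Theorem \ref{thm:count} satisfy $(2q-1)\ln q-2\le d<(2q-1)\ln q$. These intervals are disjoint.
\end{proof}

\section{Condensation of Proper Colorings}\label{sec:cond}
In this section and the next, $q$ is sufficiently large. A colorable set exists, so we may assume
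\[
(2q-1)\ln q-2\le\dc(q)<d\le(2q-1)\ln q .
\]
We write $\langle\cdot\rangle$ for the average over independent uniform proper colorings $\sigma,\tau$ of $G$. It is defined as zero if $G$ is not $q$-colorable.

\subsection{Random graph properties}

\begin{lemma}\label{lem:typical}
W.h.p.\ $G\sim\G(n,d/n)$ is \emph{typical}, meaning that:
\begin{enumerate}
\item every proper coloring has $\|a(\sigma)\|\le0.001/q$;
\item any two independent sets $I,J$ with sizes in $[0.999n/q,\,1.001n/q]$ satisfy $|I\cap J|\le0.01n/q$ or $|I\cap J|\ge0.99n/q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{eq:first}, since $\Phi(d)\le\frac1{q-1}<10^{-6}d/(2q^2)$.

For (2), let $|I|$, $|J|$ and $|I\cap J|$ equal $s$, $t$ and $p$ times $n/q$. There are at most $\exp(\frac nq((s+t-p)\ln q+O(1)))$ such pairs, with an absolute implied constant. Independence forbids $(s^2+t^2-p^2)n^2/(2q^2)-O(n)$ edges. As $d/(2q)=\ln q-o_q(1)$, the expected number of pairs is at most
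\[
\exp\Bigl(\frac nq\bigl((s-s^2+t-t^2-p+p^2)\ln q+O(1)\bigr)\Bigr).
\]
For $p\in[0.01,0.99]$, the coefficient of $\ln q$ is at most $0.002-0.0099<0$. A union bound over the sizes finishes the proof.
\end{proof}

\subsection{Contraction of small overlaps}
Define $Q=\E\langle\|\Gamma(\sigma,\tau)\|^2\rangle$ and $S=\E\langle\|a(\sigma)\|^2\rangle$.

\begin{lemma}\label{lem:cavity}
If $B_n\to0$ along a sequence of $n$, then $Q+S\to0$ along that sequence.
\end{lemma}
\begin{proof}
Fix a vertex $u$, and let $A_v=\langle\ind{\sigma_u=\sigma_v}-\frac1q\rangle$. Write $\avg_v$ for the average over $v\ne u$. Expanding the norms and using the symmetry of the vertices gives
\[
Q=\E\avg_vA_v^2+o(1),\qquad S=\E\avg_vA_v+o(1).
\]

Let $G'=G-u$, and let $\langle\cdot\rangle'$ be the corresponding average. For colorings $\sigma,\tau$ of $G'$, write $a=a(\sigma)$, $b=a(\tau)$ and $\Gamma=\Gamma(\sigma,\tau)$. Call the pair \emph{tame} if $\|a\|,\|b\|\le0.002/q$ and $|\Gamma_{ij}|\le0.02/q$ for all $i,j$. Lemmas \ref{lem:perturb}(2) and \ref{lem:typical}, together with $B_n\to0$, give
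\begin{equation}\label{eq:tame}
\E\langle\|\Gamma\|^2\rangle'=Q+o(1),\qquad \E\langle\|a\|^2\rangle'=S+o(1),\qquad \E\langle\ind{\text{not tame}}\rangle'=o(1).
\end{equation}

Define
\begin{gather*}
y_i(\sigma)=(1-\tfrac1q)^{-\deg u}\,\ind{\text{no neighbor of $u$ has color $i$ in }\sigma},\\
Y=\Bigl\langle\frac1q\sum_iy_i(\sigma)\Bigr\rangle',\qquad
T_v=\Bigl\langle\frac1q\sum_iy_i(\sigma)\Bigl(\ind{\sigma_v=i}-\frac1q\Bigr)\Bigr\rangle'.
\end{gather*}
Counting the extensions of $\sigma$ to $u$ shows that $T_v=YA_v$, and that $G$ is colorable exactly when $Y>0$.

Let $\E_u$ denote expectation over the edges at $u$. These edges are independent, so up to errors $O(1/n)$,
\[
\E_uy_i(\sigma)=g_i,\qquad \E_uy_i(\sigma)y_j(\tau)=g_ih_je^{D\Gamma_{ij}},
\]
where $g_i=e^{-d^*a_i}$, $h_j=e^{-d^*b_j}$ and $D=d/(1-\frac1q)^2$. Note that $d^*\le D\le2.1q\ln q\le q^{1.01}$. Let $\bar g$ and $\bar h$ be the averages of the $g_i$ and of the $h_j$.

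For a tame pair, $|d^*a_i|,|d^*b_j|\le0.0042\ln q$ and $D|\Gamma_{ij}|\le0.042\ln q$. Using the vanishing sums of $a$ and $\Gamma$, we obtain
\begin{align*}
g_ih_je^{D|\Gamma_{ij}|}&\le q^{0.06},\\
|\bar g-1|&\le q^{0.0042}D^2\|a\|^2/q\le q^{0.01}\|a\|,\\
\Bigl|\sum_{i,j}g_ih_j\Gamma_{ij}\Bigr|=\Bigl|\sum_{i,j}(g_i-1)(h_j-1)\Gamma_{ij}\Bigr|
&\le q^{0.0084}D^2\|a\|\|b\|\|\Gamma\|\le q^{1.01}(\|a\|^2+\|\Gamma\|^2).
\end{align*}
Pairs that are not tame contribute $o(1)$ to the expectations below, by \eqref{eq:tame} and because the integrands are bounded in terms of $q$.

If $G'$ is colorable, then
\[
\E_u(Y-1)^2=\Bigl\langle(\bar g-1)(\bar h-1)+q^{-2}\sum_{i,j}g_ih_j(e^{D\Gamma_{ij}}-1)\Bigr\rangle'+o(1).
\]
Using $|e^t-1-t|\le t^2e^{|t|}$, we get
\begin{equation}\label{eq:V}
V:=\E\bigl[\ind{G'\text{ colorable}}(Y-1)^2\bigr]\le q^{0.1}(Q+S)+o(1).
\end{equation}
Similarly, using $|e^t-1|\le|t|e^{|t|}$,
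\begin{equation}\label{eq:T2}
\E\avg_vT_v^2=\E\Bigl\langle q^{-2}\sum_{i,j}g_ih_je^{D\Gamma_{ij}}\Gamma_{ij}\Bigr\rangle'+o(1)\le q^{-0.9}(Q+S)+o(1).
\end{equation}
Finally, $(g_i-1)a_i\le0$ for every $i$, so
\begin{equation}\label{eq:T1}
\E\avg_vT_v=\E\Bigl\langle\frac1q\sum_i(g_i-1)a_i\Bigr\rangle'+o(1)\le o(1).
\end{equation}

If $Y\ge\frac12$, then $A_v^2\le4T_v^2$. The event $0<Y<\frac12$ has probability at most $4V$. On a typical graph, $\avg_vA_v^2\le\avg_v|A_v|\le3/q$. Thus \eqref{eq:V} and \eqref{eq:T2} give
\[
Q\le4\,\E\avg_vT_v^2+12V/q+o(1)\le16q^{-0.9}(Q+S)+o(1).
\]
Since $A_v=T_v+(1-Y)A_v$, \eqref{eq:T1} and the Cauchy--Schwarz inequality give
\[
S\le\sqrt{VQ}+o(1)\le4q^{-0.4}(Q+S)+o(1).
\]
Adding the last two bounds yields $Q+S\le\frac12(Q+S)+o(1)$.
\end{proof}

\subsection{Local statistics and the planted cluster}
A \emph{local statistic} is a function $s(G,\sigma)=\frac1n\sum_v\psi(v)$, where $\psi(v)$ is a bounded function of the isomorphism type of the colored ball of a fixed radius around $v$. Let $\bar s$ be the mean of $\psi$ at the root of a Poisson$(d)$ Galton--Watson tree with a uniform proper coloring.

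In the planted model, the balls around two fixed vertices converge jointly to independent copies of this colored tree. Hence $s(G^*,\sigma^*)\to\bar s$ in probability.

\begin{lemma}\label{lem:local}
If $Q+S\to0$ along a sequence of $n$, then along that sequence every local statistic satisfies
\[
\E\langle s(G,\sigma)\rangle=\bar s\,\Pr[G\text{ colorable}]+o(1).
\]
\end{lemma}
\begin{proof}
Condition on the ball $T$ around a fixed vertex. It converges in distribution to the truncated Galton--Watson tree, so we may take $T$ to be a fixed tree on $k$ vertices. The graph $G'=G-V(T)$ has law $\G(n-k,d/n)$ and is independent of the edges leaving $T$. The number $j$ of these edges is tight. Given $j$, their endpoints in $G'$ are independent and uniform, up to total variation distance $o(1)$.

Suppose that $G'$ is colorable, and let $\pi$ be the joint law of the colors of these endpoints in a uniform proper coloring of $G'$. Averaging over the endpoints,
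\[
\E\|\pi-q^{-j}\mathbf 1\|^2=\Bigl\langle\Bigl(\sum_i\rho_{ii}(\sigma,\tau)\Bigr)^j\Bigr\rangle'-q^{-j}.
\]
By \eqref{eq:chi}, Lemma \ref{lem:perturb}(2) and $Q+S\to0$, the right side tends to zero in probability on the event that $G'$ is colorable. So w.h.p.\ on this event, every proper coloring of $T$ is compatible with a fraction $(1-\frac1q)^j+o(1)$ of the colorings of $G'$. Then $G$ is colorable, and a uniform coloring of $G$ restricts to an asymptotically uniform proper coloring of $T$. Finally, $\Pr[G'\text{ colorable}]=\Pr[G\text{ colorable}]+o(1)$ by Lemma \ref{lem:perturb}(2).
\end{proof}

\begin{lemma}\label{lem:clusterlocal}
There are local statistics $s_1,s_2,\dots$ such that:
\begin{enumerate}
\item $\ln Z(G)\ge ns_L(G,\sigma)$ for every graph $G$, every proper coloring $\sigma$ and every $L$;
\item for every $\xi>0$,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\Pr\bigl[\ln|\mathcal C|>n(s_L(G^*,\sigma^*)+\xi)\bigr]=0 .
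\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a proper coloring $\sigma$ of $G$. A \emph{move} is a pair $(v,i)$ with $i\ne\sigma_v$. Moves $(u,i)$ and $(v,j)$ are \emph{adjacent} if $u=v$, or if $uv\in E$ and $\{\sigma_u,i\}\cap\{\sigma_v,j\}\ne\emptyset$. For a set $X$ of moves, let $V(X)$ be the set of their vertices. Call $X$ \emph{closed} if, for every $(v,i)\in X$, all neighbors of $v$ with color $i$ lie in $V(X)$. Unions of closed sets are closed, and so are the connected components of a closed set.

Let $z(X)$ count the proper colorings $\tau$ such that $(v,\tau_v)\in X$ whenever $\tau_v\ne\sigma_v$. Then $1\le z(X)\le\min\{2^{|X|},q^{|V(X)|}\}$. If $X$ is closed, no move conflicts with a vertex outside $V(X)$, and moves in different components do not interact. Hence $z(X)=\prod_Kz(K)$ over the components $K$ of $X$.

Let $X_L$ be the union of all connected closed sets with at most $L$ moves. Put
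\[
s_L=\frac1n\sum_K\ln z(K),
\]
where $K$ ranges over the components of $X_L$ with $|K|\le L$. Part (1) follows from $Z(G)\ge z(X_L)$. Share $\ln z(K)$ equally among the vertices of $K$. Each share is at most $\ln q$ and is determined by the ball of radius $2L+2$, so $s_L$ is a local statistic.

For (2), condition on $\sigma=\sigma^*$, whose classes have size $(1+o(1))n/q$ w.h.p. Call $X$ \emph{moderate} if every class has at least $0.51n/q$ vertices outside $V(X)$. Let $\nu_k$ be the number of connected closed moderate sets with $k$ moves. We claim that
\begin{equation}\label{eq:polymer}
\E\nu_k\le nq\,2^{-k}.
\end{equation}

A connected set has a spanning tree that uses each edge of $G^*$ at most once: first join the moves at each vertex. There are at most $4^k$ shapes for a rooted plane tree, and at most $nq$ choices for its root. A child of $(u,i)$ either lies at $u$, which gives at most $q$ choices, or is a move $(v,j)$ with $\sigma_v=i$ or $j\in\{\sigma_u,i\}$. The latter case gives at most $4n$ choices, and requires an edge that is present with probability at most $d^*/n$.

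If the set is closed and moderate, each move $(v,i)$ also forbids at least $0.51n/q$ edges from $v$ to vertices of color $i$ outside $V(X)$. These edge sets are disjoint from each other and from the edges of the tree. Each is empty in $G^*$ with probability at most $e^{-0.51d^*/q}\le q^{-1.02}$. Thus $\E\nu_k\le nq\,(4(q+4d^*)q^{-1.02})^k$, which proves \eqref{eq:polymer} for large $q$.

By \eqref{eq:polymer}, w.h.p.\ every connected closed moderate set has fewer than $\ell=\lceil2\log_2n\rceil$ moves. Let $X^*$ be the union of these sets. Every component of $X^*$ also has fewer than $\ell$ moves. Otherwise, merging the sets one at a time would produce a connected closed set with size in $[\ell,2\ell)$, and such a set is moderate. In particular, each component of $X^*$ is itself a connected closed moderate set.

For $\tau\in\mathcal C$, the moves $(v,\tau_v)$ with $\tau_v\ne\sigma_v$ form a closed moderate set, which therefore lies in $X^*$. So $|\mathcal C|\le z(X^*)$. For large $n$ we have $X_L\subseteq X^*$, and each component of $X^*$ with at most $L$ moves is a component of $X_L$. Consequently, w.h.p.
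\[
\ln|\mathcal C|\le ns_L+\sum_{k>L}k\nu_k .
\]
Part (2) now follows from \eqref{eq:polymer} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Suppose that $B_n\to0$ along an infinite subset of $\mathcal N$. Let $g>0$ be as in Theorem \ref{thm:RS}(3). By Lemma \ref{lem:clusterlocal}(1), w.h.p.\ every proper coloring of $G$ has $s_L\le\Phi(d)-g$. Lemmas \ref{lem:cavity} and \ref{lem:local} then give
\[
\bar s_L\Pr[G\text{ colorable}]\le(\Phi(d)-g)\Pr[G\text{ colorable}]+o(1)
\]
along this subset. The probability is bounded away from zero, so $\bar s_L\le\Phi(d)-g$ for every $L$.

This conclusion does not involve $n$. Since $s_L(G^*,\sigma^*)\to\bar s_L$ in probability, Lemma \ref{lem:clusterlocal}(2) shows that $|\mathcal C|\le e^{n(\Phi(d)-g/2)}$ w.h.p. Theorem \ref{thm:cluster} gives $d\le\dc(q)$, a contradiction.
\end{proof}

\section{Hardness of Counting above the Condensation Threshold}\label{sec:hard}
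In this section, $n\to\infty$ in $\mathcal N$, and $b=\liminf B_n>0$.

\subsection{Recovering a color class}

\begin{lemma}\label{lem:extract}
There are $\eps_0,c>0$ with the following property. If a randomized polynomial-time algorithm outputs an $\eps_0$-approximation to $Z(G)$ w.h.p., then a randomized polynomial-time algorithm finds an independent set of size at least $0.94n/q$ with probability at least $c$ for large $n$.
\end{lemma}
\begin{proof}
With probability at least $b/3$, the graph $G$ is typical and $\langle\ind{\text{aligned}}\rangle\ge b/2$. Fix such a graph. Let $\nu(J)$ be the probability that $J$ is a color class of a uniform proper coloring, so that $\sum_J\nu(J)=q$.

By averaging and Lemma \ref{lem:typical}, some proper coloring has a class $I$ for which the sets $J$ with $|I\cap J|\ge0.99n/q$ have total $\nu$-mass at least $p=b/(2q)$. Call these sets \emph{close}. Every other $J$ in the support of $\nu$ has $|I\cap J|\le0.01n/q$.

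For a tuple $\mathbf u=(u_1,\dots,u_k)$ of vertices, let
\[
M(\mathbf u)=\langle\ind{\sigma_{u_1}=\dots=\sigma_{u_k}}\rangle=\sum_{J\ni u_1,\dots,u_k}\nu(J).
\]
Write $M=M_1+M_0$, where $M_1$ is the contribution of the close sets. For uniform $\mathbf u\in I^k$, we have $\E M_1\ge p\,0.98^k=:2\alpha$ and $\E M_0\le q\,0.02^k$. As $M_1\le1$, it follows that $\Pr[M_1\ge\alpha]\ge\alpha$. Since $0.02<0.98^2$, we can fix $k=k(q,b)$ so large that
\[
\Pr[M_0>\alpha/1000]\le1000\,q\,0.02^k/\alpha\le\alpha/2 .
\]
Call $\mathbf u$ \emph{useful} if $M_1\ge\alpha$ and $M_0\le\alpha/1000$. At least a fraction $\frac\alpha2(2q)^{-k}$ of all tuples in $[n]^k$ is useful.

For useful $\mathbf u$, put $x_v=M(\mathbf u,v)/M(\mathbf u)$. The vector $x$ is a convex combination of indicator vectors $\mathbf 1_J$, with weight at least $0.999$ on close sets. We have $|I\triangle J|\le0.022n/q$ for close $J$, and $|I\triangle J|\le2.002n/q$ for all $J$. Hence
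\[
\|x-\mathbf 1_I\|_1\le0.025n/q .
\]

The algorithm picks $\mathbf u\in[n]^k$ uniformly and estimates $x$. For distinct vertices, inclusion--exclusion gives
\[
M(\mathbf u)=\sum_{F\subseteq\{u_1u_2,\dots,u_1u_k\}}(-1)^{|F|}\,\frac{Z(G+F)}{Z(G)},
\]
and likewise for $M(\mathbf u,v)$. Each ratio lies in $[0,1]$. Thus $\eps_0$-approximations to the counts determine $M(\mathbf u)$ and $M(\mathbf u,v)$ within additive error $3\cdot2^k\eps_0$. Let $\hat x_v$ be the ratio of the two estimates, clipped to $[0,1]$, and set $\hat x_v=0$ if it is undefined. Choose $\eps_0$ so small that $|\hat x_v-x_v|\le0.0005/q$ whenever $\mathbf u$ is useful and the counting calls involved are correct.

By Lemma \ref{lem:perturb}(1), for random $G$, $\mathbf u$ and $v$, each call fails with probability $o(1)$. So w.h.p.\ the calls for $\mathbf u$ are correct, as are the calls for all but $o(n)$ vertices $v$. With probability bounded away from zero, therefore, $\|\hat x-\mathbf 1_I\|_1\le0.026n/q$. In that case $W=\{v:\hat x_v\ge\frac12\}$ satisfies $|W\triangle I|\le0.052n/q$.

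The algorithm deletes from $W$ the vertices of a maximal matching of $G[W]$ and outputs the rest, which is an independent set. Every matching edge has an endpoint outside $I$. The output thus has size at least
\[
|W|-2|W\setminus I|=|I|-|W\triangle I|\ge0.94n/q .\qedhere
\]
\end{proof}

\subsection{Amplifying the success probability}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $h(G)$ be the success probability of the algorithm of Lemma \ref{lem:extract} on input $G$, so that $\E h\ge c$. Fix a rational $0<\delta\le0.01/(dq)$. Obtain $\widetilde G$ from $G$ by resampling each pair of vertices independently with probability $\delta$. The algorithm succeeds on $\widetilde G$ with conditional probability $Th(G)$, in the notation of Theorem \ref{thm:MOS}. That theorem, with exponents $\pm\delta/2$, gives
\[
\E(Th)^{-\delta/2}\le1/\E h^{\delta/2}\le1/c .
\]
By Markov's inequality, $Th(G)\ge n^{-1/2}$ w.h.p.

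Run the algorithm on $n$ conditionally independent copies of $\widetilde G$. W.h.p.\ at least one run succeeds. By a Chernoff bound, w.h.p.\ every copy misses at most $0.01n/q$ edges of $G$. From each returned set, delete one endpoint of every edge of $G$ inside it, and output the largest result. This is w.h.p.\ an independent set of $G$ of size at least $0.93n/q$.

Finally, $\ln d/d=(1+o_q(1))/(2q)$ in our range of $d$. So $0.9/q\ge1.7\ln d/d$ for large $q$.
\end{proof}

\end{document}
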